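# Regularization of finitely generated groups of birational transformations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a finitely generated group of birational transformations of a surface is conjugate to a group of automorphisms of a projective surface as soon as each of its elements is. This answers a question of Lonjou and Urech, over every field. We also exhibit, over every field, an infinite finitely generated subgroup of the Cremona group of rank three with no nontrivial finite quotient. This answers questions of Cantat and Cornulier in all dimensions at least three.

## 1. Introduction

Let $X$ be a geometrically integral projective surface over a field $k$. A subgroup of $\operatorname{Bir}(X)$ is *regularizable* if it acts by automorphisms on some projective surface birational to $X$. This property is often called *projectively* regularizable. By normalization and minimal resolution, the surface may be taken regular. An element is regularizable if the group it generates is.

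Lonjou [Lo1] studied the plane Cremona group through graphs of marked surfaces and their relation to the Picard–Manin hyperbolic space. Taking all marked surfaces as vertices and all blow-ups as edges gives the 1-skeleton of a CAT(0) cube complex, the *blow-up complex* of Lonjou and Urech [LU]. A group fixes a vertex exactly when it is regularizable.

Lonjou and Urech asked whether a finitely generated group of regularizable elements is regularizable. This is Question 1.1 of the survey [Lo2]. Cubical geometry alone cannot decide it, since finitely generated torsion groups can act on infinite-dimensional CAT(0) cube complexes without fixed points. The answer was known to be positive in the following cases:

* for groups with property FW (Lonjou–Urech [LU]);
* over finite fields (Genevois–Lonjou–Urech [GLU]);
* when every element has bounded degree growth, and hence for groups preserving a rational fibration (Lonjou–Przytycki–Urech [LPU], answering a question of Favre).

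We settle the general case.

**Theorem A.** *Let $X$ be a geometrically integral projective surface over any field, and let $\Gamma\subset\operatorname{Bir}(X)$ be finitely generated. If every element of $\Gamma$ is regularizable, then $\Gamma$ is regularizable.*

Finite generation is necessary, as the group of maps $(x,y)\mapsto(x,y+P(x))$, $P\in k[x]$, shows.

An element that is not regularizable has positive translation length on the blow-up complex [BD, LU]. So Theorem A gives a dichotomy for every finitely generated $\Gamma$: *either the number of base points is bounded on $\Gamma$, or it grows linearly along the powers of a single element.*

Our second result concerns higher dimensions. Finitely generated linear groups are residually finite (Malcev), and in characteristic zero they are virtually torsion-free (Selberg). Both statements extend to groups of automorphisms of varieties [BL], and to Kazhdan groups of birational transformations in characteristic zero [CX]. Cantat asked whether finitely generated subgroups of $\operatorname{Bir}(\mathbb P^d)$ are residually finite. Cornulier proved that they are sofic, and asked also whether they are locally embeddable into finite groups. Both questions appear in [Co, Question 1.5].

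**Theorem B.** *Let $k$ be any field. The subgroup of $\operatorname{Bir}(\mathbb P^3_k)$ generated by the monomial group $\mathrm{SL}_3(\mathbb Z)$ and the translation $(x,y,z)\mapsto(x,y,z+1)$ has no nontrivial finite quotient. In particular, it is neither residually finite nor virtually torsion-free. Moreover, $\operatorname{Bir}(\mathbb P^d_k)$ is not locally embeddable into finite groups for any $d\ge3$.*

We do not decide these two questions for $d=2$. Theorem B is proved in §8, independently of the rest.

**Method.** The new case of Theorem A is that of groups containing loxodromic elements. By Galois conjugation, the attracting and repelling classes of a regularizable loxodromic element involve the same points. In a counterexample $\Gamma$, we construct an element $ug^n$ that violates this symmetry.

A minimization argument, modelled on the stabilization procedure of Diller and Favre [DF], produces an infinite almost invariant set of points (§4). If this set is Zariski dense, we play ping-pong with the canonical heights of Silverman and Kawaguchi [Si, Ka] (§5). Otherwise a finite index subgroup preserves a curve, and we use the dynamics on that curve, in the spirit of [LPU] (§6).

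## 2. Points and classes

Until §7, the field $k$ is algebraically closed and $X$ is smooth.

### Points

A *model* is a smooth projective surface $Y$ with an identification $k(Y)=k(X)$. Elements of $\operatorname{Bir}(X)$ are viewed as birational self-maps of every model.

A *point* is a closed point of some model, identified with its local ring in $k(X)$. Write $q\succeq p$ if the local ring of $q$ dominates that of $p$, that is, if $q$ is equal or infinitely near to $p$. The group $\operatorname{Bir}(X)$ acts on the set of all points, preserving this order. We denote the action by $p\mapsto f_\bullet p$. The bubble space of $Y$ and the set of base points of $f$ are
$$\mathcal B(Y)=\{q: q\succeq y\text{ for some }y\in Y\},\qquad \operatorname{Bs}_Y(f)=\{p\in\mathcal B(Y):f_\bullet p\notin\mathcal B(Y)\}.$$
The following facts are standard consequences of the factorization of birational maps into blow-ups.

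* **(P1)** Distinct points of $Y$ are incomparable. For any two models, $\mathcal B(Y)\setminus\mathcal B(Y')$ is finite. If $Y'$ is the blow-up of a finite set $O\subset Y$, then $\mathcal B(Y')=\mathcal B(Y)\setminus O$.
* **(P2)** The set $\operatorname{Bs}_Y(f)$ is finite, and $Y\cap\operatorname{Bs}_Y(f)$ is the indeterminacy set $\operatorname{Ind}_Y(f)$. Every base point dominates an indeterminacy point.
* **(P3)** If $f$ is regular at $y\in Y$, then $f_\bullet y\succeq f(y)$. Equality holds if and only if $f$ is a local isomorphism at $y$. Otherwise $f(y)\in\operatorname{Ind}_Y(f^{-1})$.

**Lemma 1.** *If $f$ is regularizable, no point $p$ satisfies $f_\bullet p\succ p$.*

*Proof.* Suppose $f_\bullet p\succ p$, and let $Y$ be a model containing $p$. The $n$ points $p,f_\bullet p,\dots,f^{n-1}_\bullet p$ lie in $\mathcal B(Y)$. Their images under $f^{-n}$ lie strictly below $p$, so are not in $\mathcal B(Y)$. Thus $|\operatorname{Bs}_Y(f^{-n})|\ge n$.

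But if $f\in\operatorname{Aut}(Y')$, then $f$ preserves $\mathcal B(Y')$. Hence $|\operatorname{Bs}_Y(f^{-n})|\le|\mathcal B(Y)\,\triangle\,\mathcal B(Y')|$ for all $n$. ∎

### Classes

We recall the Picard–Manin space; see [Ca, BC]. A *Cartier class* is an element of $\varinjlim_Y \operatorname{NS}(Y)_{\mathbb R}$. Each point $p$ defines an integral Cartier class $e_p$, the class of the exceptional curve of its blow-up. For any model $Y$, the space of Cartier classes has the Hilbert completion
$$\mathcal Z=\operatorname{NS}(Y)_{\mathbb R}\oplus\ell^2(\mathcal B(Y)).$$
The classes $e_p$, $p\in\mathcal B(Y)$, have square $-1$ and are orthogonal to each other and to $\operatorname{NS}(Y)$. The intersection form has signature $(1,\infty)$.

The group $\operatorname{Bir}(X)$ acts on $\mathcal Z$ by push-forward. It acts by bounded operators preserving the form and the integral Cartier classes, and $fe_p=e_{f_\bullet p}$. For $\theta\in\operatorname{NS}(Y)_{\mathbb R}$, the number $K_Y\cdot\theta$ does not depend on $Y$, and we write it $K\cdot\theta$.

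Call a class *nef* if it is a limit of nef Cartier classes. If $q\succeq p$, then $e_q$ and $e_p-e_q$ are effective. Therefore
$$0\le\theta\cdot e_q\le\theta\cdot e_p\qquad(\theta\text{ nef},\ q\succeq p).\tag{1}$$
Write $[\theta]$ for the ray of a nonzero nef class. Two nonzero isotropic nef classes have positive product unless they span the same ray.

An element $g$ is *loxodromic* if it has a real eigenvalue $\lambda>1$ on $\mathcal Z$. The eigenspaces for $\lambda^{\pm1}$ are then lines, spanned by isotropic nef classes $\theta_g^\pm$, which we normalize by $\theta_g^+\cdot\theta_g^-=1$. The orthogonal complement of these two classes is negative definite. Hence, in operator norm,
$$\lambda^{-n}g^n\longrightarrow\big(\eta\mapsto(\eta\cdot\theta_g^-)\,\theta_g^+\big).\tag{2}$$

**Lemma 2.** *Let $g,u\in\operatorname{Bir}(X)$. Suppose that $g^n/r_n$ converges in operator norm to $\eta\mapsto(\eta\cdot\theta^-)\theta^+$, where $r_n\to+\infty$ and $\theta^\pm$ are nonzero isotropic nef classes. If $u\theta^+\cdot\theta^->0$, then $ug^n$ is loxodromic for large $n$, and $[\theta^+_{ug^n}]\to[u\theta^+]$.*

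*Proof.* The operators $ug^n/r_n$ converge to a rank one operator. It has the simple isolated eigenvalue $u\theta^+\cdot\theta^->0$, with eigenvector $u\theta^+$. Under small real perturbations, such an eigenvalue persists and stays real, and its eigenline varies continuously. ∎

**Lemma 3.** *Let $g$ be a loxodromic automorphism of a model $Y$. Then $\theta_g^\pm\in\operatorname{NS}(Y)_{\mathbb R}$ and $K\cdot\theta_g^\pm=0$. Moreover:*

*(a) For every integral Cartier class $e$, we have $\theta_g^+\cdot e=0$ if and only if $\theta_g^-\cdot e=0$.*

*(b) For every $u\in\operatorname{Bir}(X)$, we have $[u\theta_g^+]=[\theta_g^-]$ if and only if $[u\theta_g^-]=[\theta_g^+]$.*

*Proof.* Applying (2) for $g^{\pm1}$ to an ample class shows that $\theta_g^\pm\in\operatorname{NS}(Y)_{\mathbb R}$. Since $g$ fixes $K_Y$, we get $K\cdot\theta_g^\pm=0$.

The map $g$ is an automorphism of the Néron–Severi lattice, so $\lambda$ is an algebraic unit. All eigenvalues other than $\lambda^{\pm1}$ have modulus one. Hence $\lambda^{-1}$ is a Galois conjugate of $\lambda$. An automorphism of $\overline{\mathbb Q}$ sending $\lambda$ to $\lambda^{-1}$ exchanges the two eigenlines. Since $e$, $u$ and the intersection form are defined over $\mathbb Q$, both (a) and (b) follow. ∎

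**Lemma 4.** *Suppose that $\Gamma\subset\operatorname{Bir}(X)$ preserves a finite-dimensional space $V$ of Cartier classes, containing a class $\theta\neq0$ with $\theta^2=K\cdot\theta=0$. Then $\Gamma$ is regularizable.*

*Proof.* Among the models with $V\subset\operatorname{NS}(Y)_{\mathbb R}$, choose one of minimal Picard number. Let $f\in\Gamma$, with minimal resolution $f=\rho\pi^{-1}$, where $\pi,\rho:Z\to Y$.

Suppose $\rho$ is not an isomorphism. Then it contracts a $(-1)$-curve $E$, and $C=\pi(E)$ is a curve by minimality of the resolution. For $v\in V$ we have $\pi^*v=\rho^*(fv)$, so $C\cdot v=0$. Also $K_Y\cdot C\le K_Z\cdot E=-1$.

Thus $C$ is orthogonal to $\theta$ and not proportional to it, and the Hodge index theorem gives $C^2<0$. So $C$ is a $(-1)$-curve orthogonal to $V$. Contracting it contradicts the choice of $Y$.

Hence $f^{-1}$ is a morphism for every $f\in\Gamma$, and $\Gamma\subset\operatorname{Aut}(Y)$. ∎

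## 3. First properties of a counterexample

**Throughout §§3–6, we assume that $\Gamma$ is a counterexample to Theorem A.** Fix a finite symmetric generating set $S$. Let $\Theta$ be the set of positive multiples of the classes $\theta_g^+$, for $g\in\Gamma$ loxodromic. This set is $\Gamma$-invariant.

**Lemma 5.** *The group $\Gamma$ contains a loxodromic element, the surface $X$ is rational, and every ray in $\Theta$ has infinite $\Gamma$-orbit.*

*Proof.* Let $H$ be very ample on $X$, and put $\deg f=fH\cdot H$. We use two published results:

* a finitely generated group in which every element has bounded degree growth has bounded degree [LPU, Theorem 1.6];
* a group whose elements have a bounded number of base points is regularizable [LU, Proposition 3.11].

Write $f^{-1}H=D-\sum m_pe_p$, with $D\in\operatorname{NS}(X)$ and $m_p\geq1$ at each base point of $f$. By the Hodge index theorem, $\sum m_p^2\le D^2\le(\deg f)^2$. So bounded degree implies a bounded number of base points. It follows that some $g\in\Gamma$ has unbounded degree growth. It is an automorphism of some model $Y$.

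Suppose $\Gamma$ has no loxodromic element. Then $g$ is a parabolic isometry of the Lorentzian space $\operatorname{NS}(Y)_{\mathbb R}$. By the normal form of such isometries, $g^n/n^2$ converges to $\eta\mapsto(\eta\cdot\theta)\theta$ for some nonzero isotropic $\theta\in\operatorname{NS}(Y)_{\mathbb R}$. The convergence holds in operator norm on $\mathcal Z$, because $g$ permutes the $e_p$, $p\in\mathcal B(Y)$. Applying it to an ample class shows that $\theta$ may be taken nef and that $K\cdot\theta=0$. By Lemma 2, $u\theta\cdot\theta=0$ for all $u\in\Gamma$. So $\Gamma$ preserves $\mathbb R\theta$, and Lemma 4 gives a contradiction.

If $X$ is not birationally ruled, then $\operatorname{Bir}(X)$ acts regularly on the minimal model. If $X$ is birationally ruled over a curve of positive genus, then $\operatorname{Bir}(X)$ fixes the isotropic class of a fibre, and so has no loxodromic element. Hence $X$ is rational.

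Finally, the span of a finite orbit of rays in $\Theta$ would satisfy the hypotheses of Lemma 4, by Lemma 3. ∎

Call a point $p$ **essential** if $\theta\cdot e_p>0$ for some $\theta\in\Theta$. The set of essential points is $\Gamma$-invariant. By (1), a point dominated by an essential point is essential.

Given a loxodromic $g\in\Gamma$ and a point $x$, say that $u\in\Gamma$ is **adapted to $(g,x)$** if
$$u\theta_g^+\cdot e_x>0\qquad\text{and}\qquad u\theta_g^+\cdot\theta_g^->0.$$

**Lemma 6.** *Let $\Gamma_0\subset\Gamma$ have finite index, let $g\in\Gamma_0$ be loxodromic, and let $x$ be essential. Then some $v\in\Gamma_0$ is adapted to $(g,x)$. Moreover, $vg^mv^{-1}$ is adapted to $(g,x)$ for all large $m$.*

*Proof.* Choose a loxodromic $h\in\Gamma$ with $\theta_h^+\cdot e_x>0$. After passing to a power, $h\in\Gamma_0$. By Lemma 5, there is $w\in\Gamma_0$ such that $[w\theta_g^+]$ differs from both $[\theta_h^+]$ and $[\theta_h^-]$. The rays $[h^jw\theta_g^+]$ converge to $[\theta_h^+]$ without reaching it, so they are pairwise distinct. At most one of them equals $[\theta_g^-]$. Thus $v=h^jw$ is adapted for large $j$.

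By Lemma 3(b), $[v\theta_g^-]\ne[\theta_g^+]$. Hence $[vg^mv^{-1}\theta_g^+]\to[v\theta_g^+]$ by (2), which proves the last claim. ∎

The next lemma is the statement we will contradict.

**Lemma 7.** *Let $g\in\Gamma$ be a loxodromic automorphism of a model $Y$, let $x\in Y$, and let $u$ be adapted to $(g,x)$. Then for every large $n$, the sequence*
$$x_0=g^n(x),\qquad x_{j+1}=g^n(u(x_j))$$
*reaches $\operatorname{Ind}_Y(u)$.*

*Proof.* By Lemma 2, for large $n$ the element $f=ug^n$ is loxodromic and $\theta_f^+\cdot e_x>0$.

Suppose the sequence never reaches $\operatorname{Ind}_Y(u)$. Then every $f^j$, $j\ge0$, is regular at $x$, so $f^j_\bullet x\in\mathcal B(Y)$. For $H$ ample on $Y$, we get
$$f^{-j}H\cdot e_x=H\cdot e_{f^j_\bullet x}=0.$$
Applying (2) to $f^{-1}$ gives $\theta_f^-\cdot e_x=0$. Since $f\in\Gamma$ is regularizable, this contradicts Lemma 3(a). ∎

## 4. An infinite almost invariant set

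**Proposition 8.** *There are a model $Y_0$ and an infinite set $O\subset Y_0$ of essential points, contained in a single $\Gamma$-orbit, such that for all $s\in S$ and $y\in O$,*
$$y\in\operatorname{Ind}_{Y_0}(s)\quad\text{or}\quad s_\bullet y\in O.\tag{3}$$

*Proof.* For a model $Y$, let $b(Y)$ be the number of pairs $(s,p)$ with $s\in S$ and $p\in\operatorname{Bs}_Y(s)$ essential. Choose $Y_0$ minimizing $b$.

*Step 1: $b(Y_0)>0$.* Otherwise the set of essential points of $\mathcal B(Y_0)$ is $\Gamma$-invariant. Let $p$ be such a point and let $H$ be ample on $Y_0$. Then $fH\cdot e_p=0$ for all $f\in\Gamma$. By (2), $e_p$ is orthogonal to $\Theta$, which is absurd. So $\mathcal B(Y_0)$ has no essential point, that is, $\Theta\subset\operatorname{NS}(Y_0)_{\mathbb R}$. Lemma 4, applied to the span of $\Theta$, gives a contradiction.

*Step 2: construction of $O$.* Form a directed graph whose vertices are the essential points of $Y_0$. Draw an arrow $y\to s(y)$ whenever $s\in S$ is regular at $y$. The target is essential because $s(y)\preceq s_\bullet y$. Call the arrow *strict* if $s(y)\prec s_\bullet y$.

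No directed cycle contains a strict arrow. Indeed, the product $f$ of the generators along such a cycle, based at $y$, would satisfy $f_\bullet y\succ y$. This is excluded by Lemma 1.

Let $I$ be the set of vertices at which some $s\in S$ is indeterminate. It is finite, and it is nonempty by Step 1 and (P2). By (P3), every strict arrow ends in $I$. If every vertex of $I$ were the origin of a path ending with a strict arrow, then concatenating such paths would produce a cycle containing a strict arrow. So there is $y_0\in I$ such that no path starting at $y_0$ contains a strict arrow.

Let $O$ consist of $y_0$ and all vertices reachable from it. Then $O$ lies in the orbit of $y_0$ and satisfies (3).

*Step 3: $O$ is infinite.* Suppose it is finite, and let $Y'$ be the blow-up of $O$. Let $(s,p)$ be a pair counted by $b(Y')$. Then $p\in\mathcal B(Y_0)\setminus O$ and $s_\bullet p\notin\mathcal B(Y_0)\setminus O$.

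If $y=s_\bullet p$ belonged to $O$, then $s^{-1}$ would be regular at $y$, since $s^{-1}_\bullet y=p\in\mathcal B(Y_0)$. Then (3) would give $p\in O$, which is false. Hence $s_\bullet p\notin\mathcal B(Y_0)$, and $(s,p)$ is counted by $b(Y_0)$.

On the other hand, some pair $(s,y_0)$ is counted by $b(Y_0)$ but not by $b(Y')$. So $b(Y')<b(Y_0)$, a contradiction. ∎

## 5. The set $O$ is not Zariski dense

### Heights

Let $k_0\subset k$ be a finitely generated field, with algebraic closure $\bar k_0\subset k$. For every projective variety $V$ over $\bar k_0$, there is a linear map $L\mapsto h_L$ from $\operatorname{Pic}(V)_{\mathbb R}$ to real functions on $V(\bar k_0)$ modulo bounded functions, with the following properties.

* **(H1)** For every morphism $\varphi$, we have $h_{\varphi^*L}=h_L\circ\varphi+O(1)$.
* **(H2)** If $L$ is ample, then $h_L$ is bounded below. If $E$ is effective, then $h_E$ is bounded below outside the support of $E$.
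* **(H3)** If $V$ is defined over $k_0$ and $L$ is ample, then $\{y\in V(k_0):h_L(y)\le R\}$ is finite for every $R$.

In characteristic zero, these are Weil's heights for number fields and Moriwaki's heights [Mo] in general. In positive characteristic, they are the usual heights of a function field [La, Chapters 3–4], and (H3) holds because the constant field is finite.

**Lemma 9.** *Let $Z$ be a smooth projective surface over $\bar k_0$, and let $L\in\operatorname{Pic}(Z)_{\mathbb R}$ be nef with $L^2>0$. Then only finitely many irreducible curves are orthogonal to $L$. For each $D\in\operatorname{Pic}(Z)_{\mathbb R}$ and each sufficiently large $c$, we have $|h_D|\le c\,h_L+O(1)$ outside these curves.*

*Proof.* By Kodaira's lemma, $L=A+B$ with $A$ ample and $B$ effective. The curves orthogonal to $L$ are components of $B$. Their intersection matrix is negative definite, so some effective combination $E$ of them has negative degree on each of them. (Take $E=0$ if there are none.)

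For small $\varepsilon>0$, the class $A'=L-\varepsilon E$ has positive square and positive degree on each component of $B$. It has positive degree on every other curve because $A-\varepsilon E$ is ample. So $A'$ is ample, by the Nakai–Moishezon criterion for real classes.

For large $c$, the classes $cA'\pm D$ are ample. By (H2), outside $E$ we get $|h_D|\le c\,h_{A'}+O(1)\le c\,h_L+O(1)$. ∎

**Proposition 10.** *The set $O$ is not Zariski dense in $Y_0$.*

*Proof.* Suppose it is dense. Choose a loxodromic $g\in\Gamma$, with eigenvalue $\lambda>1$ and classes $\theta^\pm$, and a model $Y$ on which $g$ is an automorphism.

Choose a finitely generated field $k_0$ over which the following are defined: $Y_0$, $Y$, the birational map between them, the elements of $S$, and one point of $O$. Since $O$ lies in one orbit, all its points are defined over $k_0$. Thus $O\cap Y$ is a Zariski dense subset of $Y(k_0)$.

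We compute heights over $\bar k_0$. As $Y$ is rational, $\theta^\pm$ belong to $\operatorname{Pic}(Y)_{\mathbb R}=\operatorname{NS}(Y)_{\mathbb R}$, and this space is the same over $\bar k_0$ as over $k$.

*Step 1: canonical heights* (as in [Si, Ka]). We have $g^*\theta^-=\lambda\theta^-$ and $(g^{-1})^*\theta^+=\lambda\theta^+$. By (H1) and Tate's telescoping argument, the limits
$$h^+=\lim_{n\to\infty}\lambda^{-n}h_{\theta^-}\circ g^n,\qquad h^-=\lim_{n\to\infty}\lambda^{-n}h_{\theta^+}\circ g^{-n}$$
exist and satisfy
$$h^\pm=h_{\theta^\mp}+O(1),\qquad h^\pm\circ g=\lambda^{\pm1}h^\pm.$$

Let $N\subset Y$ be the union of the curves orthogonal to $\theta^+$. By Lemma 3(a), these are the curves orthogonal to the nef class $\theta^++\theta^-$, which has positive square. So there are finitely many of them, and $g$ permutes them.

We claim that $h^+$ is bounded on $N$. Let $\nu:\tilde C\to Y$ be the normalization of a component. Some power $g^r$, $r\geq 1$, induces an automorphism of $\tilde C$. Pull-back by this automorphism multiplies $\nu^*\theta^-\in\operatorname{Pic}^0(\tilde C)\otimes\mathbb R$ by $\lambda^r$. But an automorphism of a smooth projective curve acts on $\operatorname{Pic}^0$ with finite order. So $\nu^*\theta^-=0$, and (H1) proves the claim.

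*Step 2: choice of $x$ and $u$.* By Lemma 9 and (H3), the function $h^++h^-$ is unbounded above on the infinite set $(O\cap Y)\setminus N$. Replacing $g$ by $g^{-1}$ exchanges $h^+$ and $h^-$. So we may assume that some $x\in O\cap Y$ has $h^+(x)>0$. By Lemma 6, choose $u\in\Gamma$ adapted to $(g,x)$.

*Step 3: the effect of $u$ on heights.* Let $u=\rho\pi^{-1}$ be the minimal resolution, with $\pi,\rho:Z\to Y$. Consider the nef class
$$L=\pi^*\theta^++\rho^*\theta^-.$$
It satisfies $L^2=2\,u\theta^+\cdot\theta^->0$. A curve orthogonal to $L$ is orthogonal to $\pi^*\theta^+$, so it lies in $\pi^{-1}(N\cup\operatorname{Ind}_Y(u))$.

Apply Lemma 9 with $D=\pi^*\theta^-$ and with $D=\rho^*\theta^+$. We obtain constants $c,c'>0$ such that
$$\max\big(|h^+(y)|,\ |h^-(u(y))|\big)\le c\,\big(h^-(y)+h^+(u(y))\big)+c'\tag{4}$$
for all $y\in Y(\bar k_0)$ outside $N\cup\operatorname{Ind}_Y(u)$.

*Step 4: a trapping region.* Choose $R\ge4c'$ larger than the supremum of $h^+$ on $N\cup\operatorname{Ind}_Y(u)$. Put
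$$T=\Big\{y\in Y(\bar k_0):\ h^+(y)\ge R,\ \ |h^-(y)|\le \frac{h^+(y)}{4c}\Big\}.$$
Then $T$ is disjoint from $N\cup\operatorname{Ind}_Y(u)$. For $y\in T$, the right side of (4) is at most $\frac12h^+(y)+c\,h^+(u(y))$. Therefore
$$h^+(y)\le2c\,h^+(u(y)),\qquad |h^-(u(y))|\le2c\,h^+(u(y)).$$
If $\lambda^n\ge3c$, the point $y'=g^n(u(y))$ thus satisfies
$$h^+(y')\ge\frac{\lambda^n}{2c}\,h^+(y)\ge R,\qquad |h^-(y')|\le\frac{2c}{\lambda^{2n}}\,h^+(y')\le\frac{h^+(y')}{4c}.$$
So $g^nu(T)\subset T$. Since $h^+(x)>0$, we also have $g^n(x)\in T$ for large $n$. The sequence of Lemma 7 then stays in $T$ and never reaches $\operatorname{Ind}_Y(u)$. This is a contradiction. ∎

## 6. The case of an invariant curve

**Lemma 11.** *Let $\alpha,\beta$ be conjugate automorphisms of infinite order of a smooth projective curve $\tilde C$, and let $x\in\tilde C$ with $\alpha(x)\ne x$. For all $m\ge1$ with at most one exception, the following holds. For every finite set $F\subset\tilde C$ and every sufficiently large $n$,*
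$$(\alpha^n\beta^m)^j\alpha^n(x)\notin F\qquad\text{for all }j\ge0.$$

*Proof.* The genus is $0$ or $1$. In genus $1$, automorphisms of infinite order are translations. In genus $0$, we may assume that either $\alpha(t)=t+1$ and the characteristic is zero, or $\alpha(t)=\mu t$ with $\mu$ not a root of unity. If $\alpha(t)=t+1$ and $\beta$ fixes $\infty$, then $\beta$ is also a translation. This leaves three cases.

*Case 1: $\alpha$ and $\beta$ are translations by elements $a$ and $b$ of an elliptic curve or of $(k,+)$.* The point $x$ belongs to this group. Since $a$ has infinite order, there is a homomorphism $\chi$ from the group to $\mathbb Q$ with $\chi(a)=1$. Its value at the $j$-th point is
$$\chi(x)+n+j\,(n+m\chi(b)).$$
For large $n$, this exceeds all values of $\chi$ on $F$, for every $j\ge0$.

In the other two cases, let $k_0$ be a finitely generated field over which $\alpha$, $\beta$, $x$ and the points of $F$ are defined. Given an absolute value on $k_0$, put $T_R=\{t\in k_0:|t|>R\}$. For large $R$, this set avoids $F$ and the pole of $\beta^m$. It suffices to show, for such an $R$, that $\alpha^n(x)\in T_R$ and $\alpha^n\beta^m(T_R)\subset T_R$ for all large $n$. Note also that every periodic point of $\beta$ is fixed.

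*Case 2: $\alpha(t)=t+1$ and $\beta(\infty)\ne\infty$.* Use an embedding $k_0\subset\mathbb C$. Since $\beta^m(\infty)\neq\infty$, the set $\beta^m(T_R)$ is bounded for large $R$. Both conditions follow.

*Case 3: $\alpha(t)=\mu t$.* There is an absolute value with $|\mu|\ne1$ [Ti, Lemma 4.1]. After replacing $t$ by $1/t$ if necessary, $|\mu|>1$. We fix this choice on the field generated by $\mu$, and extend the absolute value to $k_0$.

At most one $m$ satisfies $\beta^m(\infty)=0$. For every other $m$, the set $\beta^m(T_R)$ is bounded away from $0$ when $R$ is large. Since $x\ne0,\infty$, both conditions follow. ∎

**Proof of Theorem A for algebraically closed $k$.** By Propositions 8 and 10, the Zariski closure $\overline O\subset Y_0$ has dimension one. Let $C_1,\dots,C_r$ be its one-dimensional components. Each contains infinitely many points of $O$.

By (3), each $s\in S$ is a local isomorphism at all but finitely many points of $O$, and maps these points into $O$. So $\Gamma$ permutes the $C_i$ by strict transform. Let $\Gamma_0$ be the stabilizer of $C=C_1$. It has finite index, so it is finitely generated. It acts on the normalization $\tilde C$, and we write $f\mapsto\bar f$ for this action.

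*Step 1: some $\bar w$ has infinite order.* Let $y,y'\in O\cap C$ be smooth points of $\overline O$. There is $f\in\Gamma$ with $f_\bullet y=y'$. It maps $C$ to a curve $C_i$ through $y'$, which must be $C$. Hence $f\in\Gamma_0$ and $\bar f(y)=y'$.

So the image of $\Gamma_0$ in $\operatorname{Aut}(\tilde C)$ is infinite. This image is finitely generated, and it is linear or virtually abelian. By the Burnside–Schur theorem, it contains an element $\bar w$ of infinite order, with $w\in\Gamma_0$.

*Step 2: some loxodromic $g\in\Gamma_0$ has $\bar g$ of infinite order.* Take any loxodromic $h\in\Gamma_0$. We may assume that $\bar h$ has finite order. If $[w\theta_h^+]=[\theta_h^-]$, then $[w^2\theta_h^+]=[\theta_h^+]$ by Lemma 3(b). So, replacing $w$ by $w^2$ if necessary, we have $w\theta_h^+\cdot\theta_h^->0$. By Lemma 2, we may take $g=wh^n$, where $n$ is a large multiple of the order of $\bar h$.

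*Step 3: choice of a model.* Let $Y$ be a model on which $g$ is an automorphism. The divisorial valuation defined by $C$ is $g$-invariant. If its centre on $Y$ is a point, then $g$ fixes that point and lifts to an automorphism of its blow-up. By Zariski's lemma, after finitely many such blow-ups the centre is a curve. So we may assume that $C$ has a strict transform on $Y$, with normalization $\nu:\tilde C\to Y$.

*Step 4: the contradiction.* All but finitely many points of $C\subset Y_0$ are also points of $Y$. Among them, choose $x\in O$ that is smooth on $C$ and not fixed by $\bar g$.

Let $v\in\Gamma_0$ be given by Lemma 6, and put $\alpha=\bar g$ and $\beta=\bar v\bar g\bar v^{-1}$. Choose $m$ so large that $u=vg^mv^{-1}$ is adapted to $(g,x)$ and $m$ is not the exception in Lemma 11. Apply that lemma with $F=\nu^{-1}(\operatorname{Ind}_Y(u))$.

We have $g\circ\nu=\nu\circ\alpha$, and $u\circ\nu=\nu\circ\beta^m$ outside $F$. For large $n$, the sequence of Lemma 7 is therefore
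$$x_j=\nu\big((\alpha^n\beta^m)^j\alpha^n(x)\big),$$
and it never reaches $\operatorname{Ind}_Y(u)$. This contradicts Lemma 7. So no counterexample exists. ∎

## 7. Arbitrary fields

Let $k$ be arbitrary and let $\Gamma$ be as in Theorem A. Its elements remain regularizable over $\bar k$, so $\Gamma$ is regularizable over $\bar k$. It remains to descend to $k$. For perfect fields this is [LU, Theorem 1.3]; the following argument covers all fields.

Since $\Gamma$ is finitely generated, it acts regularly on a projective model $Y$ of $k'(X)$ for some finite normal extension $k'/k$. The finite group $G=\operatorname{Aut}(k'/k)$ acts on $k'(X)$ and commutes with $\Gamma$. Let $W$ be the normalization of the closure of the rational diagonal in the product of the $G$-conjugates of $Y$. Then $G\times\Gamma$ acts regularly on $W$. So $\Gamma$ acts regularly on the projective $k$-surface $W/G$.

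The function field $M=k'(X)^G$ of $W/G$ is a finite purely inseparable extension of $k(X)$. If $M=k(X)$, we are done. Otherwise, choose a power $q$ of the characteristic with $M^q\subset k(X)$. The image of $W/G$ under the relative $q$-Frobenius over $k$ is a projective surface with a regular $\Gamma$-action. Its function field is $kM^q\subset k(X)$. Its normalization in the finite extension $k(X)$ is the required surface. This completes the proof of Theorem A. ∎

## 8. Proof of Theorem B

For $\varphi\in k(x,y)$, consider the maps
$$t(\varphi):(x,y,z)\mapsto(x,y,z+\varphi),\qquad d(\varphi):(x,y,z)\mapsto(x,y,\varphi z)\quad(\varphi\ne0).$$
They satisfy $d(\varphi)t(\psi)d(\varphi)^{-1}=t(\varphi\psi)$. Let $\Lambda$ be the group in Theorem B, generated by $\mathrm{SL}_3(\mathbb Z)$ and $t(1)$.

The maps $d(x^ay^b)$, together with the monomial maps in $(x,y)$ of determinant one, generate a subgroup $Q=\mathbb Z^2\rtimes\mathrm{SL}_2(\mathbb Z)$ of $\mathrm{SL}_3(\mathbb Z)$. Put $\xi=d(x)\in\mathbb Z^2$. Let $P$ be the finitely presented group obtained from $Q$ by adding generators $\tau,\sigma$ and relations
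$$[\tau,\mathrm{SL}_2(\mathbb Z)]=1,\quad[\sigma,\mathbb Z^2]=1,\quad[\tau,\xi\tau\xi^{-1}]=1,\quad\sigma\tau\sigma^{-1}=\xi\tau\xi^{-1}\tau^{-1}.$$

These relations hold for $\tau=t(1)$ and $\sigma=d(x-1)$. Cyclic permutations of the coordinates belong to $\mathrm{SL}_3(\mathbb Z)$, so the translation $(x+1,y,z)$ belongs to $\Lambda$. It conjugates $d(x)$ to $d(x-1)$. We thus obtain a homomorphism $P\to\Lambda$ sending $\tau$ to $t(1)\neq1$.

**Lemma 12.** *Every homomorphism from $P$ to a finite group kills $\tau$.*

*Proof.* We first show that the conjugates $v\tau v^{-1}$, $v\in\mathbb Z^2$, commute with each other. We use a trick of Baumslag [Ba]. Put $\tau_i=\xi^i\tau\xi^{-i}$, so that $\sigma\tau_i\sigma^{-1}=\tau_{i+1}\tau_i^{-1}$.

Suppose that $\tau_i$ and $\tau_j$ commute whenever $|i-j|\le n$. This is true for $n=1$. Conjugating $[\tau_0,\tau_n]=1$ by $\sigma$ shows that $\tau_1\tau_0^{-1}$ commutes with $\tau_{n+1}\tau_n^{-1}$. By the induction hypothesis, it follows that $\tau_0$ commutes with $\tau_{n+1}$. So all the $\tau_i$ commute.

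Every $v\in\mathbb Z^2$ is conjugate to a power of $\xi$ under $\mathrm{SL}_2(\mathbb Z)$, which centralizes $\tau$. Hence $\tau$ commutes with every $v\tau v^{-1}$, and so all these conjugates commute.

Now map $P$ to a finite group. The images of the $v\tau v^{-1}$ generate a finite abelian group $A$, which is a cyclic module over the group ring $R=\mathbb Z[\mathbb Z^2]$. Thus $A\cong R/J$, where $J$ is the annihilator of the image of $\tau$. The ideal $J$ is $\mathrm{SL}_2(\mathbb Z)$-invariant.

Conjugation by $\sigma$ acts on $A$ as multiplication by $\xi-1$. This map is injective, so $\xi-1$ is a unit of the finite ring $R/J$. By invariance, $v-1$ is a unit for every primitive $v\in\mathbb Z^2$.

Suppose $R/J\ne0$, and map it onto a finite field $\mathbb F$. Since $\mathbb F^\times$ is cyclic, the resulting homomorphism $\mathbb Z^2\to\mathbb F^\times$ lifts to a homomorphism $\mathbb Z^2\to\mathbb Z$. It therefore kills a primitive element $v$. The unit $v-1$ then maps to $0$, which is absurd. So $A=0$. ∎

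Consider a finite quotient of $\Lambda$. By Lemma 12 it kills $t(1)$, and hence its conjugates $t(x)$ and $t(y)$. Permuting the coordinates cyclically, we see that it kills $(x+y,y,z)$ and $(x,x+y,z)$.

The first of these maps conjugates $d(x+y)$ to $d(x)$, and the second conjugates $d(x+y)$ to $d(y)$. So the quotient kills $d(x/y)$, and hence its conjugate $\xi$. But $\xi$ is an elementary matrix, which normally generates $\mathrm{SL}_3(\mathbb Z)$. The quotient is therefore trivial. Since $\Lambda$ has nontrivial torsion and no proper subgroup of finite index, it is neither residually finite nor virtually torsion-free.

Finally, $\Lambda$ embeds in $\operatorname{Bir}(\mathbb P^d_k)$ for all $d\ge3$. Recall that a group is locally embeddable into finite groups if every finite subset injects into a finite group, preserving the products defined within the subset. Take the subset consisting of $1$, the images of the generators of $P$ and their inverses, and the images of all subwords of the finitely many relators. Such an injection would define a homomorphism from $P$ to a finite group that does not kill $\tau$. This contradicts Lemma 12 and completes the proof. ∎
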